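# Liftability and Akizuki–Nakano vanishing for singular Fano threefolds in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Fano threefold with isolated complete intersection singularities over an algebraically closed field of positive characteristic lifts to the Witt vectors, has unobstructed deformations, and satisfies Akizuki–Nakano vanishing. There is no restriction on the characteristic and no Frobenius splitting hypothesis. As a consequence, every Gorenstein terminal Fano threefold is the reduction of a smooth Fano threefold in characteristic zero.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$, and let $W=W(k)$. An *lci Fano threefold* is an integral projective threefold $X$ over $k$ with ample $-K_X$ and at worst isolated local complete intersection (lci) singularities. A *lift* of $X$ is a flat projective $W$-scheme with special fibre $X$.

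**Previous results.** Kawakami and Tanaka [KT] proved that smooth Fano threefolds lift and satisfy Akizuki–Nakano vanishing. The smooth case has since been refined. Kanemitsu and Tanaka [KaT] established Mukai's projective models, and Tanaka [Ta] proved quasi-$F$-splitting for $p>5$ and $F$-splitting for $p>11$.

For singular threefolds, the best result I know is due to Sato and Takagi [ST, Theorem 1.3]. They prove that an lci Fano threefold is unobstructed and lifts under two further hypotheses:

- $X$ is globally $F$-split;
- for some $1\le i\le p$, the system $|-iK_X|$ is free and defines a generically étale map onto its image.

In characteristic zero, Namikawa [Na] proved that Gorenstein terminal Fano threefolds are smoothable. For unobstructedness with isolated lci singularities in characteristic zero, see [Te].

**New results.** We remove the smoothness hypothesis from the lifting and vanishing theorems of [KT]. In particular, we remove both hypotheses from the lifting theorem of [ST]. Throughout, $\Omega^i_X$ denotes Kähler differentials.

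**Theorem A.** *Let $X$ be an lci Fano threefold, with $p$ arbitrary.*

1. *$X$ lifts to $W$.*
2. *$H^j(X,\Omega^i_X(-A))=0$ for every ample Cartier divisor $A$ and all $i+j<3$.*
3. *$\operatorname{Ext}^2(\Omega^1_X,\mathcal O_X)=0$. Hence the deformations of $X$ over $W$ are unobstructed.*

The singularities need not be rational or $F$-pure. The proof also determines the anticanonical system.

**Theorem B.** *Let $X$ be an lci Fano threefold, put $H=-K_X$, and write $H^3=2g-2$. Then $h^0(X,H)=g+2$, and one of the following holds.*

- **(I)** *$H$ is very ample, its section ring is generated in degree one, and $H^1(X,mH)=H^2(X,mH)=0$ for all $m\in\mathbb Z$.*
- **(II)** *$|H|$ is free and defines a double cover of a threefold of minimal degree.*
- **(III)** *$|H|$ has base points, $g\le4$, and $X$ is a double cover of a projective toric threefold.*

A double cover means a finite morphism of degree two, possibly inseparable. For case (III) in characteristic zero, compare [JR].

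By a theorem of Tanaka, Gorenstein terminal threefold singularities are isolated lci in every characteristic; see [KTk, Introduction]. Here Gorenstein includes Cohen–Macaulay.

**Corollary C.** *Every Gorenstein terminal Fano threefold $X$ over $k$ has a lift whose generic fibre is a smooth Fano threefold. In particular, $(-K_X)^3\le64$ and $\rho(X)\le10$.*

For smooth $X$, Theorem A is due to [KT], and we use their lifting theorem in that case. We make no claim about de Rham or crystalline cohomology of singular $X$.

The main new argument is Proposition 3. As in [SB] and [KT], we study the kernel of $H^1(X,\Omega^1_X)\to H^1(S,\Omega^1_S)$ for $S\in|H|$. Using a singular point of $X$, we show that this kernel is stable under the Cartier operator. It therefore cannot move with $S$, and a determinant argument forces it to vanish. The semilinear algebra is in the spirit of [GK].

## 2. Preliminaries

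From now on, $X$ is an lci Fano threefold with smooth locus $X^\circ$. Put $H=-K_X$, $\mathcal O(m)=\mathcal O_X(mH)$ and $V=H^0(X,H)$.

### 2.1. Differentials

Locally $\Omega^1_X=\mathcal F/\mathcal N$, with $\mathcal N\subset\mathcal F$ both free. Writing $D^2$ for the divided square, the complex
$$0\to D^2\mathcal N\to\mathcal N\otimes\mathcal F\to\wedge^2\mathcal F\to\wedge^2(\mathcal F/\mathcal N)\to0\tag{1}$$
is exact on $X^\circ$, and hence everywhere by the acyclicity lemma. So for $i\le2$, the sheaf $\Omega^i_X$ has depth at least $3-i$ at closed points. In particular, $\Omega_X^1$ is reflexive, $\Omega_X^2$ is torsion-free, and for $A$ ample
$$H^j(X,\Omega^i_X(-nA))=0\qquad(i+j<3,\ n\gg0).\tag{2}$$

The image of the natural map $c:\Omega^3_X\to\omega_X$ is given by the Jacobian ideal. At a point $x$ of embedding dimension $e$, it lies in $\mathfrak m_x^{e-3}\omega_X$.

The sheaves $\mathcal B^1=F_*\mathcal O_X/\mathcal O_X$ and $\mathcal Z^1=\ker(F_*\Omega^1_X\to F_*\Omega^2_X)$ are reflexive. So the Cartier sequence on $X^\circ$ extends to an exact sequence
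$$0\to\mathcal B^1\to\mathcal Z^1\xrightarrow{\ \mathsf C\ }\Omega^1_X\to0.\tag{3}$$
Surjectivity follows from $\mathsf C(a^pb^{p-1}db)=a\,db$.

### 2.2. Twisted vector fields

Wedge product and $c$ embed $\Omega_X^2$ in $T_X(-H)$. A section of $\Omega^2_X(-A)$ is therefore a derivation $\theta:\mathcal O_X\to\mathcal O_X(-L)$, where $L=H+A$.

Suppose $H^1(X,-L)=0$. If $u_{ij}$ are transition functions of $H$, then $\theta(u_{ij})/u_{ij}$ is a coboundary. So there is an operator
$$\nabla:\mathcal O_X(H)\to\mathcal O_X(-A),\qquad\nabla(fs)=\theta(f)s+f\nabla s.$$
If $\nabla V=0$, then $\theta$ kills all ratios of elements of $V$. This is automatic when $A$ is ample.

### 2.3. A pairing on Weil divisors

Let $Y$ be a normal projective threefold that is $\mathbb Q$-factorial outside a finite set, and let $L$ be an ample Cartier divisor. Define $(D,D')=D\cdot D'\cdot L$ by restricting to a general member of $|mL|$, with $m\gg0$, and dividing by $m$.

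For $(Y,L)=(X,H)$, this pairing satisfies the Hodge index theorem. For distinct prime divisors it is the degree of the closure of their intersection cycle on $X^\circ$, so it is a nonnegative integer. By linear equivalence, it is always an integer.

**Lemma 1.** *Every prime divisor $D\subset Y$ satisfies $(K_Y+L+D,D)\ge-2$. In particular, $(D,D)\ge-2$ on $X$.*

*Proof.* Let $S$ be a resolution of $D$. The different is effective, so the left side is at least $(K_S+L)\cdot L$. Contracting $(-1)$-curves orthogonal to $L$ does not change this number, so assume there are none.

If $K_S+L$ is nef, we are done. Otherwise the cone theorem shows that $S=\mathbb P^2$, or that $S$ is a $\mathbb P^1$-bundle over a curve of genus $q$ with $L$ of fibre degree one. The number is then $d(d-3)$, where $L=\mathcal O(d)$, or $2q-2$. ∎

## 3. The Cartier operator argument

In this section assume that $X$ satisfies (I). Call $X$ *strange* if the sections $s\in V$ that vanish to order at least two at some point of $X^\circ$ all lie in one hyperplane of $V$.

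**Lemma 2.** *If $S\in|H|$ is normal, then $H^0(S,\Omega^1_X|_S)=0$.*

*Proof.* By the conormal sequence, it suffices to show that $H^0(S,\Omega^1_S)=0$. We have $\omega_S\simeq\mathcal O_S$ and $\chi(\mathcal O_S)=2$. Let $\pi:\widetilde S\to S$ be the minimal resolution. Then $K_{\widetilde S}=-D$, with $D$ effective and exceptional.

Since $S$ is normal and lci, $\Omega^1_S$ is torsion-free. A nonzero section therefore gives a nonzero regular form $\alpha$ on $\widetilde S$ whose pullback to each exceptional curve is zero. If $D=0$, then $\widetilde S$ is a K3 surface, which has no nonzero $1$-forms [RS].

So $D\ne0$ and $\widetilde S$ is birationally ruled. The form $\alpha$ is pulled back along a ruling $r:\widetilde S\to B$ with $g(B)\ge1$. Every horizontal exceptional curve must thus be inseparable over $B$. Since $D$ has fibre degree two, we get $p=2$ and $D=E+D'$, with $E$ prime and $D'$ vertical. Adjunction gives
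$$0\le2g(B)-2\le2p_a(E)-2=-E\cdot D'\le0.$$
So $g(B)=1$ and $E\cap D'=\emptyset$.

If $D'\neq0$, then $\omega_{D'}$ is trivial, so $H^1(\mathcal O_{D'})\ne0$. This contradicts $R^1r_*\mathcal O_{\widetilde S}=0$. Hence $\pi_*\omega_{\widetilde S}=\pi_*\mathcal O(-E)$ is the ideal of one reduced point. As $R^1\pi_*\omega_{\widetilde S}=0$, we obtain
$$0=\chi(\omega_{\widetilde S})=\chi(\mathcal O_S)-1=1,$$
a contradiction. ∎

**Proposition 3.** *If $X$ is singular and not strange, then $H^1(X,\Omega^1_X(-1))=0$.*

*Proof.* Put $\Lambda_m=H^1(X,\Omega^1_X(m))$.

*Step 1: a semilinear automorphism of $\Lambda_0$.* By §2.2, a section of $\Omega^2_X$ gives a linear form $\nabla:V\to k$. It kills every section that vanishes doubly at a smooth point. Since $X$ is not strange, $\nabla V=0$, so the derivation kills $k(X)$. Thus $H^0(\Omega^2_X)=0$.

It follows that the inclusion of closed forms induces an injection $\iota:H^1(\mathcal Z^1)\to\Lambda_0$. Since $H^i(\mathcal O_X)=0$ for $i>0$, all cohomology of $\mathcal B^1$ vanishes. By (3), the map $\mathsf C:H^1(\mathcal Z^1)\to\Lambda_0$ is bijective. Comparing dimensions, $\iota$ is bijective too.

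So $\Phi=\mathsf C\iota^{-1}$ is a $p^{-1}$-linear automorphism of $\Lambda_0$. It has only finitely many stable subspaces, because each is spanned by fixed vectors, and the fixed vectors form a finite $\mathbb F_p$-space.

*Step 2: multiplication by a section.* Let $S=\operatorname{div}(s)$ be normal. By Lemma 2, the map $s:\Lambda_{-1}\to\Lambda_0$ is injective. Since $H^1(\mathcal O_S(-1))=0$, the restriction and conormal sequences give
$$s\Lambda_{-1}=\ker\big(\Lambda_0\to H^1(S,\Omega^1_S)\big).\tag{4}$$

The set of pairs $(x,S)$ with $x\in\operatorname{Sing}S$ has dimension $g$. Indeed, it is a $\mathbb P^{g-3}$-bundle over $X^\circ$, together with one $\mathbb P^g$ for each singular point of $X$. A non-normal $S$ has infinitely many singular points. So the non-normal members have codimension at least two in $|H|=\mathbb P^{g+1}$.

*Step 3: a quadratic form.* Fix $\xi\in\Lambda_{-1}$. Represent it by a cocycle $\xi_{ij}$ on an affine cover $\{U_i\}$ on which $\omega_X$ has generators $\omega_i$. Since $\iota$ is surjective, we can choose $\beta_i(s)\in\Omega^1_X(U_i)$, linearly in $s\in V$, such that
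$$\alpha_{ij}(s)=s\xi_{ij}+\beta_j(s)-\beta_i(s)$$
is closed. Write $s=s_i\omega_i^{-1}$, and define functions
$$q_i(s)=c\big(ds_i\wedge d\beta_i(s)\big)/\omega_i.$$

We have $d\beta_j-d\beta_i=-d(s\xi_{ij})$, and $ds_i\wedge d(s\xi_{ij})$ is divisible by $s_i$. So the $q_i$ agree where $s$ vanishes. They define a section of $\mathcal O(0,2)$ on the universal hyperplane section in $X\times|H|$. By the Künneth formula, $H^1(X\times|H|,\mathcal O(-1,1))=0$. Hence this section comes from a quadratic form $q$ on $V$:
$$q(s)=q_i(s)(x)\qquad\text{whenever }x\in U_i\text{ and }s(x)=0.$$

We claim that $q=0$. Let $x_0$ be a singular point of $X$. The map $c$ vanishes at $x_0$, so $q$ vanishes on the hyperplane $\{s:s(x_0)=0\}$. If $q\ne0$, it is therefore a product of two nonzero linear forms.

But $q$ also vanishes on the set of sections that vanish doubly at some smooth point. This set is irreducible, being the image of a vector bundle over $X^\circ$. It would then lie in a hyperplane, and $X$ would be strange. This proves the claim.

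*Step 4: stability.* Let $S=\operatorname{div}(s)$ be smooth, so that $S\subset X^\circ$. The equation $q(s)=0$ says that the pulled-back forms $\beta_i(s)|_S$ are closed. The Cartier operator commutes with pullback to $S$, so
$$\mathsf C(\alpha_{ij}(s))|_S=\mathsf C(\beta_j(s)|_S)-\mathsf C(\beta_i(s)|_S).$$
By (4), $\Phi(s\xi)\in s\Lambda_{-1}$. As $\xi$ was arbitrary, $s\Lambda_{-1}$ is $\Phi$-stable.

*Step 5: conclusion.* For each stable subspace $\Lambda'$ of dimension $n=\dim\Lambda_{-1}$, consider the linear subspace $\{s\in V:s\Lambda_{-1}\subset\Lambda'\}$. By Step 4 and Bertini's theorem, these finitely many subspaces cover a dense open subset of $V$. So one of them equals $V$.

For this $\Lambda'$, the determinant of $s:\Lambda_{-1}\to\Lambda'$ is a form of degree $n$ on $V$. By Step 2, it has no zeros in codimension one. Hence $n=0$. ∎

## 4. Anticanonical sections

We return to an arbitrary lci Fano threefold. Serre duality and the leading term of the Hilbert polynomial give
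$$\chi(mH)=(2m+1)\Big(\frac{m(m+1)}{12}H^3+\chi(\mathcal O_X)\Big).\tag{5}$$
Taking $m=1$ shows that $H^3=2g-2$ for an integer $g\ge2$.

We use the following estimate [Ko, II.1.3]. If $Y$ is an lci threefold, $C$ is a smooth projective curve, and the image of $f:C\to Y$ meets the smooth locus, then
$$\dim_{[f]}\operatorname{Hom}(C,Y)\ge-\deg f^*K_Y+3(1-g(C)).\tag{6}$$

**Lemma 4.** *We have $h^1(\mathcal O_X)\le h^2(\mathcal O_X)$, and hence $\chi(\mathcal O_X)\ge1$.*

*Proof.* We have $h^3(\mathcal O_X)=0$ and $\dim\operatorname{Pic}X\ge h^1(\mathcal O_X)-h^2(\mathcal O_X)$. Since $X$ is normal, it suffices to show that every morphism $a$ from $X$ to an abelian variety is constant.

Suppose that $af$ is nonconstant for some $f:C\to X$. Among the maps $f':C\to X$ with $af'=af$, choose one of least $H$-degree. Suppose this degree exceeds $3g(C)$. Then (6) lets us deform $f'$ while fixing a point that maps to $X^\circ$. By rigidity $af'$ stays fixed, and bend-and-break lowers the degree, a contradiction.

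So the degree of $af$ is bounded in terms of $g(C)$. This is impossible, since we may precompose $f$ with powers of Frobenius. ∎

The next argument follows Mori; compare [KK].

**Lemma 5.** *Let $Y$ be an integral projective lci threefold with $\omega_Y\simeq L^{-r}$, where $L$ is ample and $r\ge4$. Then $L^3=1$.*

*Proof.* Fix a smooth point $y$. By (6), Frobenius and bend-and-break, there is a rational curve through $y$. Let $d$ be the least $L$-degree of such a curve. By (6), the rational curves of degree $d$ through $y$ move in a family of dimension at least $rd-2$. By minimality and bend-and-break, only finitely many pass through any second point. So they sweep out a set of dimension at least $rd-1$.

Hence $d=1$, and these curves cover $Y$. A section of $L^m$ vanishing at $y$ to order greater than $m$ vanishes on all of them. So $h^0(L^m)\le\binom{m+3}3$, which gives $L^3\le1$. ∎

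**Proposition 6.** *We have $h^0(H)\ge g+2$.*

*Proof.* By (5), Lemma 4 and duality, it suffices to show that $H^1(\mathcal O(-2))=0$. We begin with Ekedahl's inseparable covers, as in [Ko, II.6] and [SB].

Let $0\ne\epsilon\in H^1(\mathcal O(-m))$, with $m\ge1$. By (2), there is a least $q=p^e$ with $F^e\epsilon=0$. Write $\epsilon_{ij}^q=f_j-f_i$. The equations $z_i^q=f_i$, glued by $z_j=z_i+\epsilon_{ij}$, define a finite flat lci cover $Y_\epsilon\to X$.

By minimality of $q$ and normality of $X$, the $f_i$ are not $p$-th powers. So $Y_\epsilon$ is integral. Its canonical divisor is the pullback of $-(1+(q-1)m)H$, and Lemma 5 gives $(q-1)m\le2$.

Thus $H^1(\mathcal O(-m))=0$ for $m\ge3$, and we are done if $p\ne2$. If $p=2$, we have shown that Frobenius kills $H^1(\mathcal O(-t))$ for $t=1,2$. So these groups equal $H^0(\mathcal B^1(-t))$.

Assume that $p=2$ and $0\neq\epsilon\in H^1(\mathcal O(-2))$. Let $\pi:Y\to X$ be the normalisation of $Y_\epsilon$. Then $\pi_*\mathcal O_Y/\mathcal O_X$ is a saturated rank one subsheaf of $\mathcal B^1$. Write it as $\mathcal O_X(Q)$. The section $\epsilon$ shows that $Q\sim2H+N$ with $N\ge0$. Over $X^\circ$ we have $K_Y=-\pi^*(H+Q)$.

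*Claim 1: $h^0(2H)\ge5g$ and $h^0(N)\ge3$.* The first inequality follows from (5) and $h^2(2H)=h^1(\mathcal O(-3))=0$.

Let $t\in\{1,2\}$. If $\epsilon'\in H^0(\mathcal B^1(-t))$ did not lie in $H^0(Q-tH)$, then $Y_\epsilon\times_XY_{\epsilon'}$ would be integral and lci, with canonical divisor $-(3+t)H$. This contradicts Lemma 5. So $h^1(\mathcal O(-t))=h^0(Q-tH)$. Since $H^0(\mathcal B^1)\subset H^1(\mathcal O_X)$, we get
$$0<h^0(Q)\le h^1(\mathcal O_X)\le h^2(\mathcal O_X)=h^0(Q-H).$$
This forces $h^0(H)\le1$. Hence $h^0(N)=h^2(H)\ge\chi(H)-1\ge3$.

*Claim 2: a prime divisor $G\subset X$ with $(G,G)>0$ satisfies $(G,Q-G)\le1$.* The threefold $Y$ is $\mathbb Q$-factorial over $X^\circ$, because $\pi$ is purely inseparable. Apply Lemma 1, with $L=\pi^*H$, to the reduced preimage of $G$. If this preimage is $\pi^*G$, we get $2(G,G-Q)\ge-2$. If it is $\frac12\pi^*G$, we get $(G,Q-G)\le2-\frac12(G,G)<2$. The claim follows, since the pairing on $X$ is integral.

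The system $|2H|$ is not composed with a pencil. Otherwise its members would have at least $5g-1$ components, counted with multiplicity, but total degree $4g-4$. So a general member has a moving prime component $G$ with $(G,G)>0$.

A moving prime component $P$ of a general member of $|N|$ satisfies $(P,Q-P)\ge2(P,H)\ge2$. By Claim 2, $(P,P)=0$. Thus $|N|$ is composed with a pencil, and by Claim 1 its general member has at least two such components. Each has $(G,P)>0$ by the Hodge index theorem. Therefore $(G,Q-G)\ge(G,N)\ge2$, contradicting Claim 2. ∎

## 5. Proof of Theorem B

Put $h=\dim V\ge g+2$. Let $\Sigma\subset\mathbb P^{h-1}$ be the image of the rational map $\varphi$ given by $|H|$. Then $\deg\Sigma\ge h-\dim\Sigma$. If $\dim\Sigma\ge2$, a general codimension two linear section of $\Sigma$ is reduced and spans a $\mathbb P^{h-3}$.

Let $\mu:Y\to X$ be the normalised graph of $\varphi$. On $Y$ write $H=M+\Delta$, with $M$ pulled back from $\Sigma$ and $\Delta$ an effective Cartier divisor. The support of $\Delta$ is the preimage of the base locus, so it contains every exceptional divisor. Put $\Delta_X=\mu_*\Delta$. Since $H+M$ is ample, every component $\Delta_i$ of $\Delta$ satisfies
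$$H^2\Delta_i,\ HM\Delta_i,\ M^2\Delta_i\ge0,\quad\text{and these are not all zero.}\tag{7}$$

### 5.1. The image is not a curve

Otherwise, the moving part of $|H|$ is a sum of $n\ge g+1$ algebraically equivalent prime divisors. Let $P$ be one of them. From $n(P,H)\le2g-2$ we get $(P,H)=1$. The equation $1=n(P,P)+(P,\Delta_X)$ then gives $(P,P)=0$ and $(P,\Delta_X)=1$.

So $\Delta_X$ has a component $D$ of multiplicity one with $(P,D)=1$. We obtain
$$(D,D)\le(D,\Delta_X)=(D,H)-n\le(2g-2-n)-n\le-4,$$
contradicting Lemma 1.

### 5.2. A residue lemma

Take general $s,t\in V$, and let $C_X$ be the closure of $\{s=t=0\}\setminus\operatorname{Bs}|H|$.

**Lemma 7.** *Suppose $C_X$ is reduced. For $u,u'\in V$ and a local generator $\omega$ of $\omega_X$, the Poincaré residue of $uu'\omega/(st)$ along $C_X$ is a regular section of the dualising sheaf $\omega_{C_X}$.*

*Proof.* Work on an affine open set and regard sections of $H$ as functions. Choose general sections $\gamma,\gamma'$ of $\mathcal O(\Delta_X)$. Then $J=(\gamma s,\gamma't)$ defines a complete intersection curve $\Xi$, which contains $C_X$ and agrees with it at its generic points.

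The residue in question is $(\gamma u)(\gamma'u')$ times the standard generator of $\omega_\Xi$. It lies in $\omega_{C_X}\subset\omega_\Xi$ provided that $(\gamma u)(\gamma'u')\in J$ at every other generic point of $\Xi$.

The local ring of $X$ at such a point is regular of dimension two. If the point is not on $\operatorname{div}(s)-\Delta_X$, then $\gamma u\in(\gamma s)$. The same argument applies to $t$. In the remaining case, it is the generic point of a base curve of the moving part. There $\gamma$ and $\gamma'$ generate $\mathcal O(\Delta_X)$, and $J$ is a reduction of the ideal $I=(\gamma V)=(\gamma'V)$. The Briançon–Skoda theorem [LT] gives $I^2\subset J$. ∎

### 5.3. The image is a threefold

Suppose $\deg\varphi\ge2$. Then
$$H^3\ge M^3\ge2(h-3)\ge H^3.$$
Equality and (7) give $\Delta=0$, $h=g+2$ and case (II).

Now suppose $\varphi$ is birational. Then $C_X$ is integral, of degree $HM^2\le2g-2$. Let $\mathcal M\subset\mathcal O_{C_X}(H)$ be the subsheaf generated by $V$. We have $h^0(\mathcal M)\ge h-2\ge g$.

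Lemma 7 gives an injection $\mathcal M\to\mathcal Hom(\mathcal M,\omega_{C_X})(H)$. By duality, $2\chi(\mathcal M)\le HM^2\le2g-2$. Hence $h^1(\mathcal M)>0$.

Clifford's argument now applies. The pairing
$$H^0(\mathcal M)\times\operatorname{Hom}(\mathcal M,\omega_{C_X})\to H^0(\omega_{C_X})$$
has no zero divisors, so $h^0(\mathcal M)+h^1(\mathcal M)\le p_a(C_X)+1$. With $\deg\mathcal M=\chi(\mathcal M)-\chi(\mathcal O_{C_X})$, this gives
$$2g-2\le2(h-3)\le\deg\mathcal M\le HM^2\le2g-2.$$
So $h=g+2$, $HM^2=H^3$, and $C_X$ misses the base locus. The last two statements say that $H(H+M)\Delta=0$ and $M^2\Delta=0$. By (7), $\Delta=0$.

Thus $C=C_X$ is an integral Gorenstein curve of genus $g$ with birational canonical map. By Rosenlicht's theorem [Ha, Theorem 1.6], this map is an embedding. By Nakayama's lemma, the support of $\varphi_*\mathcal O_X/\mathcal O_\Sigma$ misses a general linear space of codimension two. So $\varphi$ is an isomorphism in codimension one, and $C$ is smooth by Bertini's theorem.

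By Max Noether's theorem, $\operatorname{Sym}^mV\to H^0(C,mH)$ is surjective for every $m$. Put $S=\operatorname{div}(s)$. The restriction sequence shows that $H^1(S,(m-1)H)\to H^1(S,mH)$ is always injective, so these groups vanish. By induction on $m$, it also shows that $V$ generates the section ring of $S$. Repeating this for $S\subset X$ and using Serre duality gives (I).

### 5.4. The image is a surface

Put $\delta=\deg\Sigma\ge h-2\ge g$. Let $C$ be a general fibre of $Y\to\Sigma$; it lies in the smooth locus of $Y$. From $\delta(H\cdot C)=HM^2\le2g-2$ we get $H\cdot C=1$. So $C$ is integral and $\Delta\cdot C=1$.

Exactly one component $\Gamma$ of $\Delta$ therefore dominates $\Sigma$. It has multiplicity one and maps birationally to $\Sigma$. Every nonzero element of $V$ has order exactly one along $\Gamma$. By (7),
$$2g-2-\delta=H(H+M)\Delta\ge H(H+M)\Gamma,\quad\text{with equality only if }\Delta=\Gamma.\tag{8}$$

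**Step 1: the discrepancy.** Let $a$ be the coefficient of $\Gamma$ in $K_Y-\mu^*K_X$. Adjunction on $C$ gives $a=2p_a(C)-1$. In particular $a\neq0$, so $\Gamma$ is exceptional.

Suppose $a=-1$. Then $\mu(\Gamma)$ is a singular point $x$. The normalisation of $C_X$ consists of $\delta$ copies of $\mathbb P^1$, lying over points $p_1,\dots,p_\delta\in\Sigma$. Each has exactly one point above $x$. At that point the form of Lemma 7 has residue $r_i\,u(p_i)u'(p_i)$, with a constant $r_i\ne0$.

The residues of a section of $\omega_{C_X}$ above $x$ sum to zero. So the image of $V$ in $k^\delta$, which has dimension $h-2$, is totally isotropic for a nondegenerate bilinear form. This gives $\delta\ge2g$, a contradiction. Hence $a\ge1$.

Choose $s_0,s_1,s_2\in V$ such that $s_1/s_0$ and $s_2/s_0$ form a separating transcendence basis of $k(\Sigma)=k(\Gamma)$. Trivialise $H$ near the generic point of $\mu(\Gamma)$. The form
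$$ds_0\wedge ds_1\wedge ds_2=s_0^2\,ds_0\wedge d(s_1/s_0)\wedge d(s_2/s_0)$$
has order two along $\Gamma$. It equals $j\omega$, with $j$ in the Jacobian ideal and $\omega$ a generator of $\omega_X$. So $a+\operatorname{ord}_\Gamma j=2$. Since $a$ is odd,
$$a=1,\qquad p_a(C)=1,\qquad\operatorname{ord}_\Gamma j=1.$$

**Step 2: the case where $\mu(\Gamma)$ is a point $x$.** By §2.1, the embedding dimension at $x$ is at most four. Also $V\to\mathfrak m_x/\mathfrak m_x^2$ is injective. So $h=4$ and $g=\delta=2$, and (8) gives $\Delta=\Gamma$. The map from $\Gamma$ to the normal quadric surface $\Sigma$ is finite and birational, hence an isomorphism.

**Step 3: the case where $\mu(\Gamma)$ is a curve $B$.** Since $a=1$, the divisor $\Gamma$ is that of the ordinary blow-up at the generic point of $B$. The space $V$ generates $I_B/I_B^2$ generically. Otherwise the ratios of its elements would restrict on $\Gamma$ to functions on $B$, and $\Gamma$ could not dominate $\Sigma$. Hence $H(H+M)\Gamma=H\cdot B$.

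Let $\nu:\widetilde B\to B$ be the normalisation. Let $E$ be the image of $V\otimes\mathcal O_{\widetilde B}$ in $\nu^*(I_B(H))$ modulo torsion. It is a globally generated bundle of rank two. The map $\mathbb P(E)\to\Sigma$ is birational, so $\deg E=\delta$.

For local sections $s,t$ of $I_B$ and $\eta$ of $\nu_*\omega_{\widetilde B}$, the expression $ds\wedge dt\wedge\eta$ is a rational section of $\omega_X|_B$. We claim that it is regular. By bilinearity, it suffices to take $s,t$ general in a finite-dimensional space generating $I_B$. They then define a complete intersection curve $\Xi$ that equals $B$ at the generic point of $B$. The expression is the image of $\eta$ under trace and restriction,
$$\nu_*\omega_{\widetilde B}\to\omega_\Xi\simeq\omega_X|_\Xi\to\omega_X|_B,\tag{9}$$
which proves the claim. We obtain a nonzero map
$$\det E\otimes\omega_{\widetilde B}\to\nu^*\omega_X(2H)=\nu^*\mathcal O(H).\tag{10}$$

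Thus $H\cdot B\ge\delta+2g(\widetilde B)-2$. With (8), this gives
$$2g-2\ge\delta+H\cdot B\ge2\delta-2\ge2g-2.$$
So $\delta=g$, $h=g+2$, $\Delta=\Gamma$, $\widetilde B=\mathbb P^1$ and $H\cdot B=g-2$. Moreover, (10) is an isomorphism.

Fix a point of $B$ and take general $s,t\in V$. They form a regular sequence, since $\Delta_X=0$. As (10) is an isomorphism, the image of the trace in (9) contains a generator of $\omega_\Xi$ at our point. So $I_B$ kills $\omega_\Xi$, which means that $\Xi=B$ there. Also $\nu_*\omega_{\widetilde B}=\omega_B$, so $B$ is normal there.

Consequently $B\simeq\mathbb P^1$ is the base scheme, $X$ is smooth along $B$, $Y=\operatorname{Bl}_BX$, and $\Gamma=\mathbb P(E)$. Write
$$E=\mathcal O(e_1)\oplus\mathcal O(e_2),\qquad0\le e_1\le e_2,\qquad e_1+e_2=g\ge3.$$
Comparing dimensions gives $V=H^0(E)$. If $e_1>0$, then $\Gamma\simeq\Sigma$.

If $e_1=0$, then $\Sigma$ is a cone. Let $t_0,\dots,t_g$ be the monomial basis of the summand $H^0(\mathcal O(g))$, and put $\lambda=t_{i+1}/t_i$. We claim that $\lambda:Y\dashrightarrow\mathbb P^1$ is a morphism near $\Gamma$.

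At a point of $\Gamma$, write $\lambda=v/u$ with $u,v$ coprime. As local sections of $M$, we then have $t_i=wu^{g-i}v^i$ with $w$ regular. If $u$ and $v$ both vanished, all the $t_i$ would vanish doubly. But on $\Gamma$ they generate the ideal of the smooth negative section. This proves the claim.

**Step 4: a Weierstrass model.** Let $Y'$ be the normalised graph of $\lambda$ if $e_1=0$. In all other cases, including Step 2, let $Y'=Y$. Let $T$ be a copy of $\Gamma$. We now have a morphism $f:Y'\to T$ with section $\Gamma$, and $\Gamma=H-M$ is an $f$-ample Cartier divisor. Put $N=\mathcal O(\Gamma)|_\Gamma$.

Each fibre meets $\Gamma$ in one point, so it has dimension one. Outside a finite subset of $T$, the base is smooth and $Y'$ is Cohen–Macaulay. There $f$ is flat, with integral fibres of arithmetic genus one that meet $\Gamma$ in smooth points.

Locally on $T$, expand along $\Gamma$ in a local equation $\tau$. The coefficients of $1,\tau^{-2},\dots,\tau^{-m}$ define a map $f_*\mathcal O(m\Gamma)\to\mathcal O_T^{\oplus m}$. By Riemann–Roch on the fibres, it is an isomorphism outside the finite set. Both sheaves are reflexive, so it is an isomorphism everywhere.

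Choosing functions $x,y$ with poles of orders two and three now presents $Y'$, locally on $T$, by a Weierstrass equation. This equation takes values in $N^{-6}$, and its discriminant is a section of $N^{-12}$.

In the case of Step 2, $N=\mathcal O_\Sigma(-1)$. Since $H^1(\mathcal O_\Sigma(n))=0$ for all $n$, the space $H^0(X,mH)$ has a filtration with quotients $H^0(\mathcal O_\Sigma(m-j))$, for $j=0,2,3,\dots,m$. So the section ring is free over the coordinate ring of $\Sigma$ on the monomials $x^i$ and $x^iy$, where $\deg x=2$ and $\deg y=3$. It is therefore a complete intersection of degrees two and six.

**Step 5: in the case of Step 3, $e_2\le2$.** Suppose $e_2\ge3$. The minimal section $\sigma\subset T$ has $M\cdot\sigma=e_1$, $\sigma^2=e_1-e_2$ and $N\cdot\sigma=e_2-2>0$. So the discriminant vanishes on $\sigma$. The singular points of the fibres over $\sigma$ form a complete curve $\sigma_0$ disjoint from $\Gamma$.

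Along $\sigma_0$, the differential of the Weierstrass equation is a section of $f^*(\Omega_T^1\otimes N^{-6})$. The bundle $\Omega^1_T|_\sigma$ is an extension of line bundles of degrees $e_2-e_1$ and $-2$, and both degrees are less than $6(e_2-2)$. So the section is zero, and $Y'$ has embedding dimension four all along $\sigma_0$. If $e_1>0$, this contradicts the fact that $X$ has isolated singularities.

If $e_1=0$, then $H\cdot\sigma_0=0$, so $\sigma_0$ maps to a point $z\in X\setminus B$. Let $s\in V$ span the trivial summand of $E$. Any nonzero linear combination of the $t_i/s$ vanishes simply at a general point of $\sigma$. Since the Weierstrass equation has no linear term along $\sigma_0$, the pullback of this combination is not in the square of the maximal ideal at a general point of $\sigma_0$. Hence the $t_i/s$ are independent in $\mathfrak m_z/\mathfrak m_z^2$.

Take a minimal presentation of $\widehat{\mathcal O}_{X,z}$ with coordinates $T_i$ mapping to $t_i/s$. Its ideal contains the three $2\times2$ minors of
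$$\begin{pmatrix}T_0&T_1&T_2\\T_1&T_2&T_3\end{pmatrix}.$$
They are independent quadrics, so they belong to a minimal system of generators. Since $X$ is lci, they form a regular sequence. But they generate an ideal of height two, a contradiction.

**Step 6: the double cover.** In both cases we now have $g\le4$, the surface $T$ is toric, and $N^{-1}$ is nef. So $H^1(T,N^{-2})=0$, and $f_*\mathcal O(2\Gamma)\simeq\mathcal O_T\oplus N^2$. This makes $Y'$ a double cover of the toric threefold $\mathbb P_T(\mathcal O_T\oplus N^2)$.

The divisor $2H=2M+2\Gamma$ is pulled back from a line bundle on this threefold, which is necessarily nef and big. That bundle defines a birational morphism to a projective toric threefold $Z$. The maps $Y'\to Z$ and $Y'\to X$ contract the same curves. So the first factors through a double cover $X\to Z$. This proves (III). ∎

## 6. Lifting

We prove Theorem A(1). Recall from [EH] that a variety of minimal degree is a projective space, a quadric, a rational normal scroll, or a cone over the Veronese surface. It is toric unless it is a quadric. In dimension three, only the smooth quadric fails to be toric.

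**Lemma 8.** *A prime divisor on a projective toric variety lifts. So does a normal double cover of a projective toric variety or of a smooth quadric threefold.*

*Proof.* The fan of a toric variety $Z$ defines a lift $Z_W$. For a torus-invariant Weil divisor $D$, the sections of $\mathcal O_{Z_W}(D)$ have monomial bases, both globally and on each toric chart. So this sheaf is $W$-flat, it reduces to $\mathcal O_Z(D)$, and all global sections lift.

A prime divisor is defined by an injection $\mathcal O_Z(-D)\to\mathcal O_Z$. Any lift of this map has $W$-flat cokernel.

Let $f:X\to Z$ be a normal double cover. A section ring of $Z$ is a direct summand of a polynomial ring, and hence of each of its own finite extensions. So $\mathcal O_Z\to f_*\mathcal O_X$ splits, and
$$f_*\mathcal O_X=\mathcal O_Z\oplus\mathcal O_Z(-D).\tag{11}$$
For a smooth quadric, (11) holds because the cokernel is a line bundle and line bundles have no $H^1$.

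The multiplication is given by an equation $y^2=ay+b$, with $a\in H^0(D)$ and $b\in H^0(2D)$. Lifting $Z$, $D$, $a$ and $b$ gives a lift of $X$. ∎

This settles cases (II) and (III). Assume (I).

*Suppose $X$ is not strange.* If $X$ is smooth, it lifts by [KT]. If it is singular, Proposition 3 and duality give $\operatorname{Ext}^2(\Omega_X^1,\mathcal O_X)=0$. This is the obstruction space for the reduced lci scheme $X$. So $X$ lifts formally, and the ample anticanonical bundle algebraises the lift.

*Suppose the homogeneous ideal of $X$ is not generated by quadrics.* As $X$ is arithmetically Cohen–Macaulay, its ideal has generators in the same degrees as that of a general curve section $C$, which is a smooth canonical curve. If $g\le4$, then $X$ is a complete intersection, and so it lifts.

If $g\ge5$, the Enriques–Babbage–Petri theorem [SD] shows that the quadrics through $C$ cut out a surface of minimal degree $g-2$. So the intersection of the quadrics through $X$ has a four-dimensional component of minimal degree $g-2\ge3$ that contains $X$. This fourfold is toric, and Lemma 8 applies.

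*Suppose finally that $X$ is strange and its ideal is generated by quadrics.* Choose coordinates such that the hyperplane in the definition of strangeness is $\langle x_1,\dots,x_{g+1}\rangle\subset V$. Let $Q$ be a quadric containing $X$. Its differential at a point of $X^\circ$ is a section vanishing doubly there. So $\partial Q/\partial x_0$ vanishes on $X$, and hence is zero. Thus
$$Q=\gamma x_0^2+Q'(x_1,\dots,x_{g+1}),\qquad2\gamma=0.$$

If $\gamma=0$ for every $Q$, then $X$ is a cone. Being lci at its vertex, it is a complete intersection, and it lifts.

Otherwise $p=2$, and the coordinate ring of $X$ is $R'[x_0]/(x_0^2-Q_0)$, where $R'$ is generated by $x_1,\dots,x_{g+1}$. So $X$ is a flat double cover of $Z=\operatorname{Proj}R'$. By flat descent, $Z$ has at worst isolated lci singularities. Finite duality gives
$$\omega_Z\oplus\omega_Z(1)\simeq\mathcal O_Z(-1)\oplus\mathcal O_Z(-2),$$
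so $\omega_Z\simeq\mathcal O_Z(-2)$. Hence $Z$ is an lci Fano threefold of type (I).

The threefold $Z$ is not strange. Indeed, products of two linear forms span $H^0(Z,-K_Z)$, and each such product vanishes doubly at some smooth point. So $Z$ lifts, by the first case. Since $H^2(\mathcal O_Z)=H^1(\mathcal O_Z(2))=0$, both $\mathcal O_Z(1)$ and $Q_0$ lift. The equation $x_0^2=Q_0$ then defines a lift of $X$. ∎

## 7. Vanishing

We prove Theorem A(2). Part (3) then follows from Serre duality:
$$\operatorname{Ext}^2(\Omega^1_X,\mathcal O_X)^\vee\simeq H^1(X,\Omega^1_X(-H)).$$

### 7.1. Reduction to two-forms

By (3), the complex $\mathcal K=[F_*\mathcal O_X\to\mathcal Z^1]$ has cohomology sheaves $\mathcal O_X$ and $\Omega^1_X$. Since $X$ lifts, the class of $\mathcal K$ in $\operatorname{Ext}^2(\Omega^1_X,\mathcal O_X)$ vanishes on $X^\circ$, by Deligne–Illusie [DI]. This part of their theorem holds for every $p$.

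Restriction to $X^\circ$ is injective on this Ext group, because $\mathcal O_X$ has depth three at the singular points. Hence
$$\mathcal K\simeq\mathcal O_X\oplus\Omega^1_X[-1].$$

Let $A$ be ample. If $H^1(\mathcal O_X(-pA))$ and $H^0(\Omega_X^1(-pA))$ vanish, then so does
$$\mathbb H^1(\mathcal K(-A))=H^1(\mathcal O_X(-A))\oplus H^0(\Omega^1_X(-A)).$$
Descending induction along the divisors $p^eA$, starting from (2), proves the theorem for $i+j\le1$.

Now suppose we know that
$$H^0(\Omega_X^2(-A))=0\quad\text{for every ample }A.\tag{12}$$
Then $H^1(\mathcal Z^1(-A))$ injects into $H^1(\Omega^1_X(-pA))$. The same induction, applied to $\mathbb H^2(\mathcal K(-A))$, gives $H^2(\mathcal O_X(-A))=H^1(\Omega^1_X(-A))=0$. So it remains to prove (12).

### 7.2. Complete intersection rings

Statement (12) holds if the section ring $R$ of some ample line bundle $G$ is a complete intersection. Indeed, a local complete intersection of dimension four is parafactorial [SGA2, XI.3.13], so $\operatorname{Pic}X=\mathbb ZG$.

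The invariant $1$-forms on the punctured cone form a sheaf $\mathcal P$ on $X$, with exact sequences
$$0\to\Omega^1_X\to\mathcal P\to\mathcal O_X\to0,\qquad0\to\mathcal N\to\mathcal F\to\mathcal P\to0.$$
Here $\mathcal N$ and $\mathcal F$ are sums of negative powers of $G$. As $R$ is Cohen–Macaulay, all powers of $G$ have vanishing $H^1$ and $H^2$. So (1) gives $H^0((\wedge^2\mathcal P)(-A))=0$. Since $\Omega_X^2\subset\wedge^2\mathcal P$, statement (12) follows.

### 7.3. The general case

Suppose that $0\ne\theta\in H^0(\Omega^2_X(-A))$, and put $L=H+A$. By §7.1 and §2.2, the derivation $\theta$ kills $k(\Sigma)$. This is impossible in case (I).

**Case (II).** Let $f:X\to Z$ be the anticanonical double cover, with $D$ as in (11). We also write $H$ for the hyperplane class on $Z$. Finite duality gives
$$\mathcal O_Z(-H)\oplus\mathcal O_Z(-H-D)\simeq\omega_Z\oplus\mathcal O_Z(K_Z+D).$$
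Since $K_ZH^2=-2g$, the Krull–Schmidt theorem gives $D\sim-K_Z-H$, and so $DH^2=g+1$. If $g\le3$, then $Z$ is $\mathbb P^3$ or a quadric, and §7.2 applies. Assume $g\ge4$.

The derivation $\theta$ is $\mathcal O_Z$-linear and kills the first summand of (11). So it gives a nonzero section of $f^*D-H-A$. The degree of this divisor on $X$ is $4-AH^2$. On the other hand, the Hodge inequality gives
$$(AH^2)^3\ge A^3(H^3)^2\ge36.$$
So the degree is zero, and $A\sim f^*(-K_Z-2H)$. In particular, $-K_Z-2H$ is $\mathbb Q$-Cartier and ample.

Suppose $Z$ is a scroll $S(a_1,a_2,a_3)$ of degree $d=g-1\ge3$, with ruling plane $P$. Then $-K_Z-2H\sim H-(d-2)P$. Each possibility leads to a contradiction.

- If all $a_i$ are positive, this class has degree $\min a_i-(d-2)\le0$ on a minimal section.
- If exactly one $a_i$ is zero, the class is not $\mathbb Q$-Cartier.
- If two are zero, then $Z$ is singular along a line, with generic local class group $\mathbb Z/d$. But $X$ is regular above the generic point of this line, so the group is killed by $\deg f=2$.

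So $Z$ is the Veronese cone $\mathbb P(1,1,1,2)$, with $D=\mathcal O_Z(3)$ and $A\sim f^*\mathcal O_Z(1)$. By (11), the section ring of $A$ is a hypersurface, and §7.2 applies.

**Case (III).** If the base locus is a point, the section ring is a complete intersection by §5.4, Step 4, and §7.2 applies. Otherwise we have $f:Y=\operatorname{Bl}_BX\to T$, and $\theta$ is tangent to the fibres.

Near $\Gamma$, the map $f$ is smooth and $T_{Y/T}|_\Gamma=N$. Let $n$ be the order along $\Gamma$ of the rational section $\theta$ of $T_{Y/T}(-L)$. Its leading term is a nonzero section of $N^{1-n}(-L)$ on $\Gamma$.

On the rulings of $\Gamma\to B$, the bundle $N$ has degree $-1$ and $L$ has degree zero. So $n\ge1$. We cannot have $n=1$, since $L\cdot B>0$. For $n=2$, the direct image on $B$ is $E(-2H-A)$. It has no sections, because $e_2\le2$ and $(2H+A)\cdot B\ge3$. Hence $n\ge3$.

On a general fibre $C$, we therefore obtain a nonzero derivation with values in $\mathcal O_C(-L-n\Gamma)$. This line bundle has degree at most $-5$. That is impossible if $C$ is smooth.

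If $C$ is singular, consider the induced rational vector field on its normalisation $\mathbb P^1$. It has no pole above a node. Above a cusp it has a pole of order at most two, because it takes both $t^2$ and $t^3$ to regular sections. We thus get a nonzero section of a line bundle on $\mathbb P^1$ of degree at most $2-5+2<0$. This contradiction proves (12), and with it Theorem A. ∎

## 8. Proof of Corollary C

Let $X$ be Gorenstein and terminal. Embed it by $|mH|$, with $m\gg0$. By Theorem A and the Euler and conormal sequences, its normal bundle has vanishing $H^1$. So $[X]$ has an irreducible open neighbourhood $U$ in the Hilbert scheme over $W$ that is smooth over $W$.

Choose a lift in $U$, and let $X'$ be its geometric generic fibre. It is a Fano threefold with isolated lci singularities. We check that it is terminal.

For a closed point $x$ of a normal lci threefold, in any characteristic, the minimal log discrepancy satisfies [IR]
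$$\operatorname{mld}(x)=\inf_n\big(3(n+1)-\dim J_n(x)\big),$$
where $J_n(x)$ is the scheme of $n$-jets at $x$. After a finite extension of $W$, a singular point of $X'$ extends to a section. The jets along this section are defined by weighted homogeneous equations in variables of positive weight. So their dimension can only increase under specialisation. Since $X$ is Gorenstein and terminal, its minimal log discrepancies at closed points are at least two. The same therefore holds for $X'$, which is terminal.

By Namikawa's theorem [Na], $X'$ deforms to a smooth Fano threefold, and the pluri-anticanonical embedding deforms with it. So the smooth members form a nonempty open subset of $U$.

Take a nonzero function near $[X]$ that vanishes on the complement of this subset. It gives a nonzero element of
$$\widehat{\mathcal O}_{U,[X]}\simeq W[[t_1,\dots,t_r]].$$
A nonzero power series cannot vanish on all of $(pW)^r$. A point where it does not vanish gives a lift of $X$ with smooth generic fibre.

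The anticanonical degree is constant in this family. Every line bundle on $X$ lifts, since $H^2(\mathcal O_X)=0$. So $\rho(X)$ is at most the Picard number of the geometric generic fibre. The bounds $64$ and $10$ now follow from the classification of smooth Fano threefolds in characteristic zero [IP]. ∎
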